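\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\tc}{\tilde\chi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Soliton resolution and dispersive decay for non-integrable perturbations of the Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

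\begin{abstract}
We prove that soliton resolution for the Benjamin-Ono equation persists when the flux is changed by any sufficiently small term of quartic or higher order. Large localized data evolve into finitely many solitons and a remainder which decays like $t^{-\frac12}$ and scatters to a linear wave. No spectral or genericity condition is imposed. For small localized data there is at most one soliton, whatever the size of the perturbation. Thus the conjecture of Ifrim and Tataru holds for this entire class of equations, for data which are also small in $H^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the Benjamin-Ono equation with a perturbed flux,
\begin{equation}\label{gbo}
\p_t u=\p_x(|D|u-f(u)),\qquad f(u)=u^2+g(u),\qquad u(0)=u_0,
\end{equation}
for a real valued function $u$ on $\R\times\R$. Here $|D|=H\p_x$, and $H$ is the Hilbert transform. With these signs the linear waves move to the left. When $g=0$ the equation is completely integrable, and it has the solitons
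\[
Q_c(x-ct),\qquad Q_c(x)=cQ(cx),\qquad Q(y)=\frac{2}{1+y^2},\qquad c>0.
\]
For small $g$ these deform into solitary waves $Q^g_c$, see Lemma~\ref{l:sol}, but integrability is not expected to survive.

Ifrim and Tataru \cite{IT} proved that for $g=0$ small localized data have the linear $t^{-\frac12}$ decay up to an exponentially long time, at which a soliton may appear. They conjectured that every such solution is either dispersive or the sum of one soliton and a dispersive part. Soliton resolution for the integrable equation has since been established in Sobolev norms. Gassot, G\'erard and Miller \cite{GGM} proved it for regular decaying data, using G\'erard's explicit formula \cite{G}. Pan and Tian \cite{PT} weakened the hypotheses, Badreddine, Killip and Vi\c san \cite{BKV} obtained a local version for $L^2$ data, and Frank and Read \cite{FR} constructed the inverse scattering transform in $L^2$ and proved a modified resolution there. Pointwise asymptotics in the self-similar region are given in \cite{GGM2} for a class of rational data.

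All these results rest on exact formulas for the solution. Since the Benjamin-Ono equation is only the first term of a long wave expansion, one would like to know whether the resolution remains true when higher order terms are restored. The model for such a statement is the work of Deift and Zhou \cite{DZ} on small higher order perturbations of the defocusing cubic Schr\"odinger equation, where there are no solitons. Without integrability, the radiation has been described near a single soliton for some other one dimensional equations, see for instance \cite{GPR,CG}, and large data resolution is known for radial energy critical wave equations \cite{DKM,JL}. We know of no earlier large data result of this kind for \eqref{gbo} with $g\neq0$.

To state ours, let $\Pi$ be the projection to positive frequencies, and let $L_Uh=-i h_x-\Pi(Uh)$ be the Lax operator. We call $c>0$ a \emph{speed of $U$} if $-c/2$ is an eigenvalue of $L_U$.

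\begin{theorem}\label{t:main}
For each $R>0$ there are $\ep_0>0$ and $C$ with the following property. Let $0<\ep\le\ep_0$, and assume that
\begin{equation}\label{hyp}
g(s)=s^4g_0(s),\quad g_0\in C^\infty(\R),\quad \|g_0\|_{C^{10}}\le\ep,\qquad \|u_0\|_{H^2}+\|xu_0\|_{L^2}\le R.
\end{equation}
Then the solution to \eqref{gbo} is global, with $\|u(t)\|_{H^2}\le C$. There are $n\geq 0$ numbers $c_j^+\in(0,C]$, at mutual distance at least $1/C$, and centers $x_j(t)$, for which the following hold.

a) The remainder $u_{rad}=u-\sum_{j=1}^nQ^g_{c_j^+}(x-x_j(t))$ satisfies
\begin{equation}\label{decay}
|u_{rad}(t,x)|+|Hu_{rad}(t,x)|\le Ct^{-\frac12},\qquad t>0,\quad x\in\R.
\end{equation}

b) The limits $x_j^+=\lim_{t\to\infty}(x_j(t)-c_j^+t)$ exist, and there is $u_+\in H^2$ so that
\[
\lim_{t\to\infty}\Big\|u(t)-\sum_{j=1}^nQ^g_{c_j^+}(\cdot-c_j^+t-x_j^+)-e^{t\p_x|D|}u_+\Big\|_{H^s}=0,\qquad s<2.
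\]

c) The Hausdorff distance between $\{0,c_1^+,\dots,c_n^+\}$ and the set formed by $0$ and the speeds of $u_0$ is at most $C\ep^{\frac18}$.
\end{theorem}

Negative times are covered by the symmetry $(t,x)\to(-t,-x)$. The rate in \eqref{decay} is optimal whenever $u_+\ne0$, since most of the mass of a linear wave stays in a region of size $t$.

The theorem applies to a full ball of data. This includes data, such as zero and the multi-solitons, for which an arbitrarily small change creates a new soliton. That soliton can be arbitrarily slow and can form arbitrarily late, yet the constant in \eqref{decay} is uniform. In particular, data near a Benjamin-Ono multi-soliton resolve into slightly modified copies of its solitons, at most one additional slow soliton, and a linear wave. For small data the size of $g$ is irrelevant:

\begin{theorem}\label{t:small}
Let $g$ be any smooth function with $g(s)=O(s^4)$ at $s=0$. If $\|u_0\|_{H^2}+\|xu_0\|_{L^2}$ is small enough, then the solution to \eqref{gbo} is global, and satisfies a) and b) above with $n\le1$ and $C=C(g)$.
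\end{theorem}

Our starting point is the nonlinear vector field discovered in \cite{IT},
\begin{equation}\label{Z}
Z(U)=xU+2t\big(|D|U-U^2+|\Pi U|^2\big),
\end{equation}
whose $L^2$ norm is conserved when $g=0$. The proof has three main ingredients.

The first is a fixed time statement. A bound for $Z(U)$ forces the Weyl function of $L_U$ to be an approximate solution of a Riccati equation. This separates the eigenvalues, uniformly down to zero energy, and leads to a pointwise description of $U$ as a sum of solitons and an $O(t^{-\frac12})$ error. No solution formula is involved, so the argument tolerates forcing terms and a slow growth of $Z$.

The second concerns the choice of $U$. For a perturbed soliton, $Z$ grows linearly in time. We therefore form $U$ by replacing each soliton of $u$, as it emerges, with the Benjamin-Ono soliton of the same speed and position. Near the solitons, $U$ then solves the Benjamin-Ono equation with a source which is essentially linear in the radiation.

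The third is a local energy decay estimate for $Z$, which controls this source. Here we conjugate each soliton away with a Blaschke factor. Virial estimates for a transformed problem go back to Martel \cite{M} and to Kowalczyk, Martel and Mu\~noz \cite{KMM}, and our weight is the one used by Kenig and Martel \cite{KM}.

We do not treat cubic terms in $g$. These have long range, and should change the phase of the radiation.

\begin{conjecture}
The bound \eqref{decay} remains true for small perturbations $g(s)=O(s^3)$, with modified scattering in place of linear scattering.
\end{conjecture}

\section{Definitions and notations}

We write $\|\cdot\|$ for the $L^2$ norm and $\la h,k\ra=\int h\bar k\,dx$. We set $D=-i\p_x$ and fix $\delta=\frac1{100}$.

\subsubsection*{The Hardy space} Let $L^2_+=\Pi L^2$ and $T_Uh=\Pi(Uh)$. For real $F$ we have $2\Pi F=F+iHF$. Functions in $L^2_+$ extend to the upper half-plane, and
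\begin{equation}\label{div}
\Pi\frac{F}{x-\omega}=\frac{\Pi F-\Pi F(\omega)}{x-\omega},\qquad \Pi F(\omega)=\frac1{2\pi i}\int\frac{F\,dx}{x-\omega},\qquad \Im\omega>0.
\end{equation}
If $\hat h\in H^1(0,\infty)$, where $\hat h(\xi)=\int e^{-ix\xi}h\,dx$, we set $I(h)=\hat h(0+)$ and $Xh=xh+\frac{1}{2\pi i}I(h)$. Thus $X$ acts as $i\p_\xi$ on $(0,\infty)$, and $X\Pi F=\Pi(xF)$. It follows that
\begin{equation}\label{X}
\la Xh,k\ra-\la h,Xk\ra=-\frac{i}{2\pi}I(h)\overline{I(k)},\qquad [X,T_U]h=\frac i{2\pi}I(h)\,\Pi U.
\end{equation}

\subsubsection*{Weighted norms} We set $\|F\|_{H^s_w}=\|\jy^{-1}F\|_{H^s}$. Fourier multipliers with Lipschitz symbols, such as $|D|$, $D\Pi$ and $(1+2|D|)^{-1}$, have their usual orders in the Sobolev spaces with weights $\jy^{\pm1}$. This fails for $\Pi$. However, $\Pi$ is bounded on $\jy^{\pm\frac14}L^2$. By Calder\'on's commutator estimate, it is also bounded for the norm
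\begin{equation}\label{cald}
\|F\|+\|\omega F\|_{H^{1/2}},
\end{equation}
uniformly for $\omega$ in bounded subsets of $W^{1,\infty}$.

\subsubsection*{Scaling} To work \emph{at scale $c$} means to replace $U$ by $c^{-1}U(\cdot/c)$ and $t$ by $c^2t$. Then $Z$ becomes $Z(\cdot/c)$, so its norm is multiplied by $c^{1/2}$. A flux $\Phi$ becomes $c^{-2}\Phi(\cdot/c)$, and speeds are divided by $c$. We will always have $t^{-1/2}\le c\les1$, and we write
\begin{equation}\label{par}
\tau=c^2t,\qquad \zeta=1+c^{\frac12}t^\delta\les\tau^\delta,\qquad \eta=\ep c^2.
\end{equation}
The rescaled perturbation $c^{-2}g(cs)$ satisfies $|g^{(k)}(s)|\les\eta|s|^{4-k}$ for $k\le4$ and $c|s|\les1$. When $c$ depends on time, we rescale using its value at the instant under consideration.

\subsubsection*{The solitons} These are given by the following lemma.

\begin{lemma}\label{l:sol}
Given $c_0$, for small $\ep$ there is a smooth family $Q_c^g=Q_c+\Delta_c$, $0<c\le c_0$, of even solutions to $(|D|+c)Q^g_c=f(Q^g_c)$ such that
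\[
|\p_x^k(c\p_c)^l\Delta_c|\les\ep c^{3+k}\la cx\ra^{-2-\min(k,1)},\qquad k\le4,\quad l\le1.
\]
\end{lemma}

\begin{proof}
At scale $c$ the equation is $\Delta=(1+|D|)^{-1}(2Q\Delta+\Delta^2+g(Q+\Delta))$. The kernel of $(1+|D|)^{-1}$ is integrable and is $O(y^{-2})$ at infinity, with derivative $O(y^{-3})$. Hence $(1+|D|)^{-1}Q$ is compact on the space of even $C^6$ functions which are $O(\jy^{-2})$ together with their derivatives. The kernel of $|D|+1-2Q$ is spanned by the odd function $Q'$, see \cite{BBSSB}, so the implicit function theorem applies. The expression in parentheses is $O(\eta\jy^{-4})$ with its derivatives, which yields the extra decay for $k\ge1$.
\end{proof}

\subsubsection*{Local theory} By the classical energy method, see \cite{ABFS}, the problem \eqref{gbo} is locally well-posed in $H^2$, and solutions continue while this norm is bounded. For Schwartz data, weighted energy estimates as in \cite[Section 7]{IT} show that $\la x\ra u\in C^1_tH^k$ for every $k$. We work with such data until Section~\ref{s:scat}.

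\section{The scaling vector field and the Lax operator}

Let $U\in H^2$ be real with $xU\in L^2$, and set $q=\Pi U$, $L=L_U=D-T_U$. This operator is selfadjoint in $L^2_+$, with essential spectrum $[0,\infty)$. By Wu \cite{W}, each negative eigenvalue $-c/2$ is simple, and the projection $q_c$ of $q$ on its eigenspace satisfies
\begin{equation}\label{wu}
\|q_c\|^2=\pi c.
\end{equation}
For $\kappa$ outside the spectrum we define the Weyl function $B$ by
\[
\cR=(L-\kappa)^{-1},\qquad m(\kappa)=\cR q,\qquad B(\kappa)=\int U\,dx+\la m(\kappa),q\ra.
\]
Then $\Im B=\|m\|^2\Im\kappa$. The vector field \eqref{Z} can be written as
\[
Z=2\Re z,\qquad z=(X+2tL)q.
\]

\subsection{The evolution} We use the Lax pair in the form given in \cite{KLV}. Let
\[
P_U=-i\p_x^2+P^1_U,\qquad P_U^1h=-2\p_x\Pi(Uh)+2q_xh=-2qh_x-2\p_x\Pi(\bar qh).
\]
This operator is antisymmetric, and if $U_t=\p_x(|D|U-U^2)$ then $L_t=[P_U,L]$ and $q_t=P_Uq$. Its real form $\cP_UF=2\Re P_U\Pi F=\p_x|D|F+\cP^1_UF$ is antisymmetric on real $L^2$.

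\begin{lemma}
If $U_t=\p_x(|D|U-U^2)+F$, then
\begin{align}
(\p_t-\cP_U)Z&=Z'F:=(x+2t|D|)F+t(HU\,HF-3UF),\label{Zt}\\
\p_tB(\kappa)&=\int F\,(1+m(\kappa))(1+\overline{m(\bar\kappa)})\,dx.\label{Bt}
\end{align}
\end{lemma}

\begin{proof}
The right hand sides are the derivatives of $Z$ and $B$ in the direction $F$, so we may take $F=0$. Then $B$ is conserved because of the Lax pair. As in \cite{G,KLV}, \eqref{X} gives
\begin{equation}\label{XP}
[X,P^1_U]=2T_U,\qquad [X,P_U]=-2L.
\end{equation}
Hence $z_t=P_Uz$.
\end{proof}

\subsection{The Riccati equation} For the rest of this section and the next one, time is fixed.

\begin{proposition}\label{p:ric}
Let $\beta(\kappa)=B(\kappa)/(2\pi\kappa)$. Then
\begin{gather}
2tq+(x+2t\kappa)m+i\beta=e,\qquad e:=\cR z-i\cR m-i\beta m,\label{M}\\
\Big|B'+\frac{B^2}{2\pi\kappa}\Big|\le2\|z\|\|m\|.\label{ric}
\end{gather}
\end{proposition}

\begin{proof}
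The equation $(D-\kappa)m=q+\Pi(Um)$ shows that $m$ is in the domain of $X$. Evaluating its Fourier transform at $0+$ gives $I(m)=-2\pi\beta$. By \eqref{X} we have $[X,L]h=ih-\frac i{2\pi}I(h)q$. Therefore $(X+2tL)m=e$, which is \eqref{M}. Pairing this with $q$ and using \eqref{X} again,
\[
\la m,z\ra+i\beta\int U\,dx=\la\cR z,q\ra-iB'-i\beta\Big(B-\int U\,dx\Big).
\]
Thus $i(B'+\beta B)=\la z,m(\bar\kappa)\ra-\la m(\kappa),z\ra$, and \eqref{ric} follows.
\end{proof}

The exact solutions of this Riccati equation are $1/B=\frac1{2\pi}\log\kappa+const$, in agreement with the zero energy asymptotics of Kaup and Matsuno \cite{KaM}. We need only a weakened form of \eqref{ric}.

\begin{lemma}\label{l:weyl}
Assume that $\|U\|+|\int U|\les1$, and that
\begin{equation}\label{ric2}
\Big|B'+\frac{B^2}{2\pi\kappa}\Big|\les d^{-\frac34}(1+|B|),\qquad 0<d=\Im\kappa\le1.
\end{equation}
Then distinct speeds of $U$ satisfy $|c-c'|\gtrsim1$. There are $O(1)$ speeds, and
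\begin{equation}\label{Bb}
\Big|B(\kappa)+\sum_c\frac{\pi c}{\kappa+c/2}\Big|\les1,\qquad\kappa\notin[0,\infty).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $U\ne0$. In the upper half-plane $\mu=1/B$ has negative imaginary part, tends to zero at the eigenvalues, and satisfies $|\mu'-\frac1{2\pi\kappa}|\les d^{-3/4}(|\mu|+|\mu|^2)$. Along a path $\gamma$ starting at $\kappa_0$, let $\nu(\kappa)=\mu(\kappa_0)+\frac1{2\pi}\log(\kappa/\kappa_0)$. By Gronwall's inequality,
\begin{equation}\label{path}
|\mu-\nu|\les\int_\gamma d^{-\frac34}|\nu|(1+|\nu|)\,|d\kappa|\quad\text{provided that}\quad\int_\gamma d^{-\frac34}(1+|\nu|)^2|d\kappa|\ll1.
\end{equation}

Suppose that $\lambda<\lambda'<0$ are eigenvalues with $s=\lambda'-\lambda\ll1$. Go from $\lambda$ to $\lambda'$ along the legs of a right isosceles triangle. If $s\le|\lambda|/2$, then $|\nu|\les s/|\lambda|$, and \eqref{path} at $\lambda'$ gives $s/|\lambda|\les s^{5/4}/|\lambda|$. If $s>|\lambda|/2$, then $|\nu|\les1+\log(2s/d)$, and we get $\log2\les s^{1/4}$. Both are impossible. This proves the separation. The speeds are bounded by \eqref{wu}, so their number is bounded too.

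Next we bound $B(\kappa_0)$ when $\Re\kappa_0\ge0$. This is clear for $d\ge\frac12$. If $|\kappa_0|\ge C_1$ with $C_1$ large, we integrate \eqref{ric2} downward from $d=1$. While $|B|\le C_1$ we have $|B'|\les d^{-3/4}(1+|B|)$, so $|B|\les1$ independently of $C_1$, and the argument closes. If $|\kappa_0|\le C_1$, we use the arc $\kappa_0e^{i\theta}$, $0\le\theta\le\theta_0\ll1$, on which $d\gtrsim|\kappa_0|\theta$. If we had $|\mu(\kappa_0)|\le\theta_0/4\pi$, then at its endpoint \eqref{path} would give
\[
\Im\mu\ge\theta_0/4\pi-O\big((C_1\theta_0)^{\frac14}\theta_0\big)>0.
\]
Hence $|B(\kappa_0)|\le4\pi/\theta_0$. This proves \eqref{Bb} for $\Re\kappa\ge0$.

Finally, the function in \eqref{Bb} is a constant plus $\int_{[0,\infty)}(\lambda-\kappa)^{-1}d\rho(\lambda)$, with $\rho\ge0$. For $\Re\kappa<0$ its values at $\kappa$ and $i|\kappa|$ differ by at most $2\Im B(i|\kappa|)\les1$.
\end{proof}

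\section{The pointwise decay bound}

Let $t\ge1$. Here we assume that $U$ is as in Lemma~\ref{l:weyl}, and that $\|Z\|\les t^\delta$. Fix a constant $\sigma\le\frac1{20}$ so that distinct speeds satisfy $|c-c'|\ge10\sigma\max(c,c')$. A speed is called \emph{visible} if $c\ge t^{-1/2}$. To it we attach the interval $I_c=\{|x-ct|\le\sigma ct\}$. These intervals are disjoint. We also set
\[
\varphi(y)=\Pi Q=\frac i{y+i}.
\]

\begin{proposition}\label{p:point}
a) Outside the intervals $I_c$ we have $|q|\les t^{-\frac12}$.

b) Each visible speed $c$ has a center $x_c$ with the following property. At scale $c$, with $y=x-x_c$ and $p=q-\varphi(y)$,
\begin{equation}\label{cone}
|x_c-\tau|\les\zeta,\qquad \|\jy^{-1}p\|_{L^2\cap L^\infty}+\sup_J\|p\|_{H^1(J)}\les\frac\zeta\tau,
\end{equation}
where $J$ runs over the intervals of length $\sigma$ in $I_c$.

c) We have $|q-\sum_{c\ \mathrm{visible}}\Pi Q_c(\cdot-x_c)|\les t^{-\frac12}$ on $\R$.
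\end{proposition}

\begin{proof}
We begin with a local Sobolev bound. Suppose that $\|\la x-x_0\ra^{-1}U\|\les1$, and let $\chi$ be a unit bump function at $x_0$. Then for real $\lambda$ and $h\in H^1\cap L^2_+$,
\begin{equation}\label{sob}
\|\chi h\|_{L^\infty}+\|(D-\lambda)\chi h\|\les\|h\|+\|\chi(L-\lambda)h\|.
\end{equation}
Indeed,
\[
(D-\lambda)\chi h=\chi(L-\lambda)h+(D\chi)h+[\chi,\Pi](Uh)+\Pi(U\chi h).
\]
The commutator is bounded in $L^2$ by $\int\la x-x_0\ra^{-1}|Uh|\les\|h\|$. The last term is bounded by $\|\chi h\|_{L^\infty}\le\|\chi h\|^{1/2}\|(D-\lambda)\chi h\|^{1/2}$, and is absorbed.

a) Rescale to $t=1$, so that $\|z\|\les1$; the bound \eqref{Bb} is scale invariant. Given $x_0$ outside the intervals, take $\kappa=-x_0/2+i$. Then $|\kappa+c/2|\gtrsim c$ for all speeds, so $|B|+\|m\|+\|e\|\les1$. Since $x+2\kappa=x-x_0+2i$, \eqref{M} gives $\|\la x-x_0\ra^{-1}q\|\les1$. Now we use \eqref{sob} and the equations
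\begin{equation}\label{me}
(L-\kappa)m=q,\qquad(L-\kappa)e=z-im-i\beta q
\end{equation}
to get $|m(x_0)|+|e(x_0)|\les1$. Evaluating \eqref{M} at $x_0$ yields $|q(x_0)|\les1$.

b) At scale $c$ the eigenvalue is $\lambda=-\frac12$, and $\|z\|\les\zeta$. On the circle $\Gamma=\{|\kappa-\lambda|=\sigma\}$ we have
\[
\|\cR\|+|\beta|\les1,\qquad\|m(\kappa)\|^2\les\|m(i)\|^2=\Im B(i)\les1,\qquad\|e\|\les\zeta.
\]
By \eqref{M}, $\|\la x-x_0\ra^{-1}q\|\les1$ for $x_0\in I_c$. Hence \eqref{sob} and \eqref{me} give $\|m\|_{H^1(J)}\les1$ and $\|e\|_{H^1(J)}\les\zeta$ on $\Gamma$.

Inside $\Gamma$ we write, using \eqref{wu},
\[
m=\frac{q_c}{\lambda-\kappa}+m_*(\kappa),\qquad\beta=-\frac1{\lambda-\kappa}+\beta_*(\kappa),
\]
with $m_*\perp q_c$ and $\beta_*$ holomorphic, and $\beta_*(\lambda)$ real. As $\cR m=\p_\kappa m$, the residue of \eqref{M} is the Fokas-Ablowitz relation \cite{FA}
\[
(x-\omega)q_c=i(1+m_*(\lambda)),\qquad\omega=\tau-i\beta_*(\lambda)+\pi^{-1}\la z,q_c\ra.
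\]
It shows that $I(q_c)=2\pi$ and $\la Xq_c,q_c\ra=\pi\omega$. Then $\Im\omega=-1$ by \eqref{X}. With $x_c=\Re\omega$ we obtain $|x_c-\tau|\les\zeta$ and
\begin{equation}\label{qc}
p=(q-q_c)+\varphi\,m_*(\lambda).
\end{equation}
The function $h(\kappa)=q+(\kappa-\lambda)m(\kappa)$ is holomorphic inside $\Gamma$, with $h(\lambda)=q-q_c$ and $h'(\lambda)=m_*(\lambda)$. On $\Gamma$, \eqref{M} reads $2\tau h=e-i\beta-(x-\tau)m$. So $\jy^{-1}h$ has size $\zeta/\tau$ in $L^2$ and in $H^1(J)$. By Cauchy's formula the same is true of $\jy^{-1}(q-q_c)$ and $\varphi m_*(\lambda)$. Further, for $x\in I_c$ we may divide \eqref{M} by $x+2\tau\kappa$, which has size $\tau$ on $\Gamma$, and integrate:
\[
q-q_c=\frac1{2\pi i}\oint_\Gamma\frac{e-i\beta}{x+2\tau\kappa}\,d\kappa.
\]
Thus $\|q-q_c\|_{H^1(J)}\les\zeta/\tau$. By \eqref{qc} this proves \eqref{cone}, except for the $L^\infty$ bound outside $I_c$. There $\jy\gtrsim\tau+|x|$, while a) and the bounds just proved for the other speeds give $|p|\les1+|x|/\tau$.

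c) This follows from a) and b), since $c\zeta/\tau\les t^{-1/2}$ and $|\Pi Q_c(\cdot-x_c)|\les t^{-1/2}$ outside $I_c$.
\end{proof}

\section{The linearization at a soliton}

Consider the soliton $Q=Q(y)$, where $y$ is a translate of $x$. We have $HQ=yQ$ and $2|\varphi|^2=Q$. For real $V$ and $p=\Pi V$, expanding \eqref{Z} at time $\tau$ gives
\begin{equation}\label{expand}
Z(Q+V)=(x-\tau)(Q+V)+\tau\mathcal AV+2\tau(|p|^2-V^2),
\end{equation}
where $\mathcal AV=(1+2|D|)V+HQ\,HV-3QV$.

The Blaschke factor $\Theta=\frac{y-i}{y+i}=1-2\varphi$ satisfies $D\Theta=Q\Theta$, and $L^2_+=\Theta L^2_+\oplus\mathbb C\varphi$. We define
\[
NF=\Pi\frac F{y-i},\qquad Th=\Pi(\bar\Theta h)=h+2iNh,
\]
and, on real functions,
\[
\cT F=2\Re T\Pi F=F-4\Im NF,\qquad\cK F=F+2|D|\cT F.
\]
Then $\cT^*F=2\Re(\Theta\Pi F)$ and $\cT\cT^*=1$. The operator $1-\cT^*\cT$ is the orthogonal projection on the span of $Q$ and $yQ$. Also $N$ maps $H^s_w$ to $H^s$, so $\cT$ is bounded on $H^s_w$.

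\begin{lemma}\label{l:lin}
We have
\begin{equation}\label{inter}
T(P_Q+\p_y)=(P_0+\p_y)T,\qquad\mathcal AV=\cT^*\cK V-\pi^{-1}\la V,Q\ra Q.
\end{equation}
Moreover, for real $V\in H^2$,
\begin{equation}\label{Kinv}
\|V\|_{H_w^{3/2}}\les\|\cK V\|_{H_w^{1/2}}+|\la V,Q\ra|+|\la V,Q'\ra|.
\end{equation}
\end{lemma}

\begin{proof}
For $h\in L^2_+$ we have $Q\Theta h\in L^2_+$, so no projection is needed in computing
\[
(P_Q+\p_y)\Theta h=\Theta(P_0+\p_y)h+i(|D|Q+Q-Q^2)\Theta h.
\]
The last term vanishes, and the first identity follows by taking adjoints.

Next, $\Pi\mathcal AV=(1+2L_Q)p-2\Pi(V\varphi)$. Since $TL_Q=DT$ and $\bar\Theta\varphi=-\bar\varphi$, applying $T$ gives $(1+2D)Tp+2\Pi(\bar\varphi p)=p+2DTp$. Since $(1+2L_Q)\varphi=0$, the inner product of $\Pi\mathcal AV$ with $\varphi$ is $-\la V,Q\ra$. As $\|\varphi\|^2=\pi$, this proves the second identity.

For \eqref{Kinv}, let $w=\Pi\cK V=p+2DTp$, and write $p=\Theta h+a\varphi$ with $h=Tp$. Then $(2D+\Theta)h=w-a\varphi$. Let $S=(1+2|D|)^{-1}$. Using $D\varphi=\varphi^2$ one checks that
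\[
h=Sw+2\varphi S^2w-a\varphi
\]
is a solution. It is the only one, because the homogeneous solution $e^{-iy/2}\varphi$ is not in $L^2_+$. Now $p=w-2Dh$, and \eqref{div} gives
\[
p\equiv Sw-4\varphi\,D\Pi S^2\cK V-4(y-i)\varphi^2NS^2\cK V\pmod{\mathbb C\varphi^2}.
\]
Here $2\Re Sw=S\cK V$, so the real part of the right hand side is bounded in $H_w^{3/2}$ by $\|\cK V\|_{H_w^{1/2}}$. The space $\Re(\mathbb C\varphi^2)$ is spanned by $Q'$ and $\p_cQ_c|_{c=1}$. The component in this space is controlled by the two inner products in \eqref{Kinv}, since $\la\p_cQ_c,Q_c\ra=\pi$.
\end{proof}

We also need a version of the commutator estimates in \cite{KM}.

\begin{lemma}\label{l:KM}
Let $a=\arctan(y/M)$, $M>0$. Then for real $W$,
\[
2\int aW\,\p_y|D|W\,dy=-2\big\||D|^{\frac12}(\sqrt{a'}\,W)\big\|^2+O(M^{-1})\int a'W^2dy.
\]
\end{lemma}

\begin{proof}
Rescale to $M=1$. With $\theta=a(x)-a(y)$ we have $\sin\theta=(x-y)/(\la x\ra\jy)$. Hence the operator $\jy([a,\p_y|D|]+2\sqrt{a'}|D|\sqrt{a'})\jy$ has kernel
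\[
\frac2\pi\,\frac{\la x\ra\jy(\theta-\sin\theta)}{(x-y)^3}.
\]
This is $O(\la x\ra^{-2}\jy^{-2})$ if $|\theta|\le3\pi/4$. Otherwise $x$ and $y$ have opposite signs and size at least $1$. In both cases the kernel is $O((|x|+|y|)^{-1})$, and Hilbert's inequality applies.
\end{proof}

\section{The decomposition and the bootstrap argument}

We now return to a solution $u$ with Schwartz data satisfying \eqref{hyp}. We will choose a large constant $K=K(R)$, then a large $A=A(K)$, and finally a small $\ep_0$. Implicit constants may depend on $K$. Until the end of Section~\ref{s:new} they do not depend on $A$.

\subsection{The setup} At each time we keep a finite list of solitons. The $j$-th one enters the list at a time $t_j>1$, and has parameters $c_j(t)$, $x_j(t)$ for $t\ge t_j$. We denote by $Q_j$, $Q_j^g$, $\Delta_j$ the profiles of Lemma~\ref{l:sol} with speed $c_j$, centered at $x_j$. The parameters are determined by
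\begin{equation}\label{orth}
\la u-Q^g_j,Q^g_j\ra=\la u-Q^g_j,\p_xQ^g_j\ra=0.
\end{equation}
With sums taken over the current list, we set
\[
v=u-\sum Q_j^g,\qquad\Delta=\sum\Delta_j,\qquad U=u-\Delta=v+\sum Q_j.
\]
The list is initially empty. A new soliton is added, as described in Section~\ref{s:new}, whenever $\|v\|_{L^\infty}$ reaches $2At^{-1/2}$. Between these times $U_t=\p_x(|D|U-U^2)+F$, where
\begin{equation}\label{F}
F=\p_x\Big(\Phi^0+\sum(|D|+\dot x_j)\Delta_j\Big)-\sum\dot c_j\p_c\Delta_j,\qquad\Phi^0=-2U\Delta-\Delta^2-g(u).
\end{equation}

From now on $q$, $Z$, $B$ refer to $U$. On an interval $[0,T]$ we make the bootstrap assumptions
\begin{gather}
\|U\|_{H^2}\le K,\qquad\|Z\|\le K\la t\ra^\delta,\label{B1}\\
\int_0^T\la t\ra^{\frac14}\Big(\|F\|+\Big|\int F\,dx\Big|\Big)dt+\sum t_j^{\frac14}\|\Delta_j(t_j)\|_{L^1\cap L^2}\le1.\label{B2}
\end{gather}

\begin{lemma}
Under these assumptions, $U(t)$ satisfies the hypotheses of Lemma~\ref{l:weyl}, uniformly in $t$.
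\end{lemma}

\begin{proof}
The bound for $\int U$ follows from \eqref{B2}. For $d=|\Im\kappa|\le2$ we have $|B|\les d^{-1}$ and $\|m\|_{H^1}\les\|m\|+\|Lm\|\les d^{-1}$. By \eqref{Bt} and its analogue for the jumps at $t_j$,
\begin{equation}\label{Bdiff}
|B_t(\kappa)-B_s(\kappa)|\les\la s\ra^{-\frac14}d^{-2},\qquad s\le t,
\end{equation}
where the subscript denotes time. Take $s=\min(t,d^{-16})$. At time $s$, \eqref{ric} gives \eqref{ric2}, since $16\delta+\frac12<\frac34$. By \eqref{Bdiff} and Cauchy's estimate, $|B_t-B_s|\les d^2$ and $|B_t'-B_s'|\les d$. So \eqref{ric2} holds at time $t$ as well.
\end{proof}

This fixes $\sigma=\sigma(K)$, and Proposition~\ref{p:point} applies for $t\ge1$. Our last bootstrap assumption is that, for $j\ne k$,
\begin{equation}\label{B3}
\begin{gathered}
c_j\ge\tfrac12At^{-\frac12},\qquad|c_j-c_k|\ge5\sigma\max(c_j,c_k),\\
|U-Q_j|\le A^{-\frac12}c_j\quad\text{for }|x-x_j|\le c_j^{-1}.
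\end{gathered}
\end{equation}

\subsection{The modulation parameters} We call $\cC_j=\{|x-x_j|\le\sigma c_jt/2\}$ the $j$-th \emph{cone}. A \emph{cutoff} for it is a fixed smooth function of $(x-x_j)/(c_jt)$, supported in its interior and equal to $1$ on its middle half. Given a cutoff $\chi$, we denote by $\tc$ another one which equals $1$ near the support of $\chi$. We single out one cutoff $\chi_j$.

When we study the $j$-th soliton at scale $c_j$ we use the notations \eqref{par}, drop the index from $Q$, $Q^g$, $\dot c$, $\dot x$, and set
\[
y=x-x_j,\quad V=U-Q,\quad p=\Pi V,\quad\Delta^\flat=\Delta-\Delta_j,\quad r=u-Q^g=V+\Delta^\flat.
\]

\begin{lemma}\label{l:mod}
The solitons in the list correspond to distinct visible speeds of $U$, and their cones are disjoint. At scale $c_j$ we have, for intervals $J\subset\cC_j$ of length $\sigma$,
\begin{gather}
|x_j-\tau|\les\zeta,\qquad\|\jy^{-1}p\|_{L^2\cap L^\infty}+\|p\|_{H^1(J)}+\|\jy^{-1}r\|\les\zeta/\tau,\label{C1}\\
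|\p_y^k\Delta^\flat|\les\eta\tau^{-2}\quad\text{in }\cC_j,\quad k\le3,\label{C2}\\
|\dot x-1|\les\varrho,\qquad|\dot c|\les\varrho^2,\qquad\varrho:=\|\chi_jV\|_{H^0_w}+\zeta\tau^{-\frac32}\les\zeta/\tau.\label{C3}
\end{gather}
\end{lemma}

\begin{proof}
For $|x-x_j|\le c_j^{-1}$ we have $U\ge c_j/2\gg t^{-1/2}$. By Proposition~\ref{p:point} this interval lies in some $I_c$, and on it $|Q_j-Q_c(\cdot-x_c)|\les A^{-1/2}c_j$. The reciprocals of these two functions are quadratic polynomials, so at scale $c_j$
\[
|c-1|+|x_c-x_j|\les A^{-\frac12}.
\]
By \eqref{B3}, different solitons give different speeds. Also $\cC_j\subset I_c$. In the original variables the distance from $x_k$ to $\cC_j$ is $\gtrsim\max(c_j,c_k)t$, so Lemma~\ref{l:sol} gives \eqref{C2}, as well as $\|\jy^{-1}\Delta^\flat\|\les\tau^{-1}$.

Now \eqref{orth} and \eqref{cone} show that the inner products of $Q_c(\cdot-x_c)-Q$ with $Q^g$ and $\p_yQ^g$ are $O(\zeta/\tau)$. These inner products depend nondegenerately on $(c,x_c)$. Therefore $|c-1|+|x_c-x_j|\les\zeta/\tau$, and \eqref{cone} implies \eqref{C1}.

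In the moving frame,
\begin{equation}\label{rt}
r_t=\p_y(\mathcal Lr+O(r^2))+(\dot x-1)\p_y(Q^g+r)-\dot c\,\p_cQ^g,\qquad\mathcal L=|D|+1-f'(Q^g).
\end{equation}
We have $\mathcal L\p_yQ^g=0$ and $\mathcal L\p_y^2Q^g=f''(Q^g)(\p_yQ^g)^2$. By \eqref{C1} and \eqref{C2},
\begin{equation}\label{rloc}
\|\jy^{-2}r\|_{L^1}+\|\jy^{-\frac32}r\|\les\varrho.
\end{equation}
Differentiating \eqref{orth} now gives \eqref{C3}.
\end{proof}

In the original variables \eqref{C3} implies
\begin{equation}\label{cdot}
|\dot c_j|\les t^{-\frac32}.
\end{equation}
We will have $c_j(t_j)=(1+O(A^{-1}))At_j^{-1/2}$, so $c_j(t)/c_j(t_j)=1+O(A^{-1})$. Together with Lemma~\ref{l:mod}, this improves all three bounds in \eqref{B3}. The length of the list is $O(1)$.

\subsection{Adding a soliton}\label{s:new} By Proposition~\ref{p:point} and the proof of Lemma~\ref{l:mod}, $\Pi v$ equals the sum of $\Pi Q_c(\cdot-x_c)$ over the visible speeds not in the list, up to an $O(t^{-1/2})$ error. Each term is $O(t^{-1/2})$ outside its own interval. So if $c$ is the largest such speed, or zero if there is none, then $\|v\|_{L^\infty}=2c+O(t^{-1/2})$. In particular
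\begin{equation}\label{vinf}
\|\Pi v\|_{L^\infty}\les At^{-\frac12}.
\end{equation}

Suppose that $\|v\|_{L^\infty}$ reaches $2At^{-1/2}$. By \eqref{B1} this does not occur for $t\le1$. Then $c=(A+O(1))t^{-1/2}$, and at scale $c$ we have $\|\jy^{-1}(u-Q^g(\cdot-x_c))\|\les A^{-1}+\ep$. The implicit function theorem gives a solution $(c_j,x_j)$ of \eqref{orth} within $O(A^{-1})$ of $(1,x_c)$. We add it to the list. Then \eqref{B3} holds with room to spare. The remaining unlisted speeds are at most $(1-10\sigma)c$, so $\|v\|_{L^\infty}$ drops strictly below the threshold.

We now fix $A$, and allow constants to depend on it. At time $t_j$, the function $U$ changes by $-\Delta_j$. At scale $c_j$ we have $\tau\les1$, $|\Pi\Delta_j|\les\eta\jy^{-1}$ and $\|\jy^{-1}q\|\les1$, so $Z$ changes by $O_{L^2}(\eta)$. In the original variables,
\begin{equation}\label{jump}
\|\Delta_j(t_j)\|_{L^1\cap H^2}\les\ep t_j^{-1},\qquad\|Z(t_j+)-Z(t_j-)\|\les\ep.
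\end{equation}

It remains to improve \eqref{B1} and \eqref{B2}. Once this is done, continuity between the times $t_j$ and \eqref{jump} show that the construction continues for all time.

\section{The energy estimates}

For $t\le1$ we have $F=-g(u)_x$ and $\|xu\|\les1$, so $\|F\|+\|Z'F\|\les\ep$. By \eqref{Zt}, $\|Z\|\le R+O(\ep)$. In what follows $t\ge1$.

\subsection{The corrected vector field} We split the flux in \eqref{F} into a far part and near parts:
\[
F=\p_x\Psi+\sum(\p_x\Phi_j-\dot c_j\p_c\Delta_j),\qquad\Psi=\Big(1-\sum\chi_j\Big)\Phi^0,\quad\Phi_j=\chi_j\Phi^0+(|D|+\dot x_j)\Delta_j.
\]
We also set $b=-\p_U\Psi=(1-\sum\chi_j)(2\Delta+g'(u))$.

By \eqref{vinf} and the Gagliardo-Nirenberg inequalities, $\|v_x\|_{L^\infty}\les t^{-1/6}$ and $\|v_x\|_{L^4}^2\les t^{-1/2}$. In the \emph{far region}, that is on the support of $1-\sum\chi_j$, the same bounds hold for $u_x$ and $U_x$. There we also have $|q|\les t^{-1/2}$ and $|\p_x^k\Delta|\les\ep t^{-3/2}$ for $k\le3$. Hence
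\begin{equation}\label{far}
\begin{gathered}
\|b\|_{L^\infty}+\|\Psi\|_{H^1}+\|\Psi_x+bU_x\|_{H^2}\les\ep t^{-\frac32},\qquad\|\Psi\|_{L^\infty}\les\ep t^{-2},\\
\|b_x\|_{L^\infty}+\|b_{xx}U_x\|\les\ep t^{-\frac76}.
\end{gathered}
\end{equation}

Instead of $Z$ we estimate
\[
Y=Z+2t\Psi+\sum\alpha_jQ_j,\qquad\alpha_j=-\frac t\pi\la u-Q_j^g,\Delta_j\ra.
\]
At scale $c_j$, \eqref{rloc} gives $|\alpha_j|\les\eta\tau\varrho\les\eta\zeta$. So in the original variables
\begin{equation}\label{YZ}
\|Y-Z\|\les\ep t^\delta,
\end{equation}
and $\|Y\|\les\zeta$ at each scale $c_j$. Let $\cT_j$ be the operator $\cT$ attached to $Q_j$. We measure the local energy near $Q_j$ by
\[
\ell_j=\|W_j\|_{H_w^{1/2}}+\tau^{-\frac12}c_j^{-\frac12}t^\delta,\qquad W_j=\cT_jY,
\]
where the norm is taken at scale $c_j$. At that scale $\|U\|\les c_j^{-1/2}$, so
\begin{equation}\label{floor}
\tau^{-\frac12}(\zeta+\|V\|)\les\ell_j.
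\end{equation}

\begin{lemma}\label{l:ell}
At scale $c_j$, for any cutoff $\chi$, we have
\begin{gather}
\tau\|\chi V\|_{H_w^{3/2}}+\tau\varrho\les\ell_j,\label{ell}\\
\tau\|\jy\Phi_j\|_{H^{3/2}}\les\eta\ell_j,\qquad\tau\|\jy\Phi_j\|_{H^1}\les\eta\zeta.\label{Phi}
\end{gather}
\end{lemma}

\begin{proof}
Since $\cT$ annihilates $(x-\tau)Q$, \eqref{expand} and \eqref{inter} give
\[
\tau\cK V=W_j-\cT E,\qquad E=(x-\tau)V+2\tau(|p|^2-V^2)+2\tau\Psi+\sum_{k\ne j}\alpha_kQ_k.
\]
From the kernel of $N$ we see that, for any $E$,
\begin{equation}\label{loc}
\|\chi\cT E\|_{H_w^{1/2}}\les\|\tc E\|_{H_w^{1/2}}+\int|(1-\tc)E|\,y^{-2}dy.
\end{equation}
By \eqref{C1}, the first two terms of $\tc E$ have $H^1_w$ norms $O(\zeta\tau^{-1/2})$ and $O(\zeta^2/\tau)$. The last two are $O(\tau^{-1})$ in each $H^1(J)$. For the last one we use that, in the original variables, $c_k^2|x-x_k|^2\gtrsim\tau_j\tau_k$ in $\cC_j$. The integral in \eqref{loc} is bounded by
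\[
\tau^{-\frac12}\|V\|+\tau\|\jy^{-1}p\|^2+\tau^{-\frac32}\zeta.
\]
Hence $\tau\|\chi\cK V\|_{H_w^{1/2}}\les\ell_j$ by \eqref{floor}. Next we write
\[
\cK(\chi V)=\chi\cK V+[\cK,\chi]\tc V-\chi\cK(1-\tc)V.
\]
The commutator has norm $O(\tau^{-1})$ on $L^2$ and on $H^1$, and $\|\tc V\|_{H^1}\les\zeta\tau^{-1/2}$. The last term is bounded in $W^{1,\infty}$ by $\int|(1-\tc)V|y^{-2}\les\zeta\tau^{-3/2}$. Finally, by \eqref{orth} the inner products of $\chi V$ with $Q$ and $Q'$ are $O(\zeta\tau^{-3/2}+\eta\|\chi V\|_{H^0_w})$. Now \eqref{ell} follows from \eqref{Kinv}.

Using the equations for $Q$ and $Q^g$ we find
\begin{equation}\label{Phij}
\begin{split}
\Phi_j={}&(\dot x-1)\Delta_j+(1-\chi_j)(f(Q^g)-Q^2)\\
&-\chi_j\big[2\Delta_jV+(2Q^g+2V+\Delta^\flat)\Delta^\flat+g(Q^g+r)-g(Q^g)\big].
\end{split}
\end{equation}
The second term is $O(\eta y^{-4})$, with its derivatives. In the cone, $(|Q^g|+|r|)^3\les\jy^{-2}$. So Moser's estimate bounds the difference of the $g$ terms in $H^s(J)$, $s=1,\frac32$, by $\eta\jy^{-2}\|r\|_{H^s(J)}$. Together with \eqref{C2} and \eqref{C3} this yields
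\[
\|\jy\Phi_j\|_{H^s}\les\eta(\varrho+\|\tc_jV\|_{H^s_w}+\tau^{-2}),
\]
which implies \eqref{Phi}.
\end{proof}

\begin{lemma}\label{l:Y}
The function $Y$ solves
\begin{equation}\label{Yt}
(\p_t-\cP_U)Y=-bY_x+\sum(\cT_j^*G_j+E_j)+O_{L^2}(\ep t^{-1}),
\end{equation}
where $G_j$ is supported in the support of $\tc_j$, and at scale $c_j$
\[
\|\jy G_j\|_{H^{-1/2}}+\tau^{\frac12}\|E_j\|\les\eta\ell_j.
\]
\end{lemma}

\begin{proof}
We use \eqref{Zt}, and consider the far and near terms separately.

\emph{The far terms.} With $\mathcal S=x\p_x+2t\p_t$ we have
\[
Z'\Psi_x+(\p_t-\cP_U)(2t\Psi)=(\mathcal S+2)\Psi-2t\cP^1_U\Psi+t(HU\,H\Psi_x-3U\Psi_x).
\]
The last two terms are bounded by $t\|\p_x(\bar q\Psi)\|+t\|q\,\Pi\Psi_x\|$. By \eqref{far} and \eqref{vinf} this is $O(\ep/t)$, except possibly for the contribution of $\Pi Q_j$ to the second norm. With $\omega=x_j+i/c_j$ we have $|\Pi Q_j|=|x-\omega|^{-1}$, so \eqref{div} gives
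\[
\|\Pi Q_j\,\Pi\Psi_x\|\les\Big\|\frac{\Psi_x}{x-\omega}\Big\|+c_j^{\frac12}\int\frac{|\Psi|\,dx}{|x-\omega|^2}\les\ep t^{-2}.
\]
In the far region $|\mathcal S\chi_j|\les1$ and $|\mathcal S\Delta|\les\ep t^{-3/2}$. Therefore $\mathcal S\Psi=-b\,\mathcal SU+O_{L^2}(\ep t^{-3/2})$. The equation for $U$ gives
\[
\mathcal SU=Y_x-2t\p_x|q|^2-U-\sum\alpha_j\p_xQ_j+2t(F-\Psi_x).
\]
By \eqref{Phi} and \eqref{cdot}, $\|F-\Psi_x\|\les t^{-1/2}$. So in the far region all terms after $Y_x$ are $O_{L^2}(t^{1/2})$. Their product with $b$ is $O_{L^2}(\ep/t)$.

\emph{The near terms.} We work at scale $c_j$, and place in $E_j$ every term of size $\eta\zeta\ell_j/\tau$ or $\eta/\tau$ in $L^2$. This includes $\dot c\,Z'\p_c\Delta_j$, which has size $\eta\tau\varrho^2$. Next,
\[
Z'\Phi_j'=\tau\mathcal A\Phi_j'+(x-\tau)\Phi_j'+\tau(HV\,|D|\Phi_j-3V\Phi_j').
\]
By \eqref{C1} the last two terms have size $\zeta\|\jy\Phi_j\|_{H^1}\les\eta\zeta\ell_j/\tau$. We apply \eqref{inter} to the first, and set $G_j=\tau\tc_j\cK\Phi_j'$. The bound for $G_j$ follows from \eqref{Phi}, because
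\[
\cK=1+2|D|-8\Im D\Pi(y-i)^{-1}.
\]
The part we have cut away is $\tau\cK((1-\tc_j)\Phi_j')+\tau[\cK,\tc_j]\Phi_j'$. It goes into $E_j$ by \eqref{Phij} and \eqref{Phi}. We are left with
\begin{equation}\label{left}
\Big(\dot\alpha_j-\frac\tau\pi\la\Phi_j',Q\ra\Big)Q+\alpha_j(\p_t-\cP_U)Q.
\end{equation}
Since $\cP_QQ=-Q'$ and $P^1_V\varphi=-2(p+\overline{p(i)})\varphi'$, we have $\|(\p_t-\cP_U)Q\|\les\zeta/\tau$. As $|\alpha_j|\les\eta\ell_j$, the second term in \eqref{left} goes into $E_j$.

For the first term, note that $\mathcal L\Delta_j'=-\mathcal LQ'=(f'(Q^g)-2Q)Q'$. By \eqref{rt}, \eqref{Phij} and parity,
\begin{align*}
-\frac d{dt}\la r,\Delta_j\ra&=\la(f'(Q^g)-2Q)r,Q'\ra+O(\eta\varrho^2),\\
\la\Phi_j',Q\ra&=\la(f'(Q^g)-2Q)r,Q'\ra+O(\eta\varrho^2+\eta\tau^{-2}).
\end{align*}
The linear terms cancel, and the coefficient of $Q$ in \eqref{left} is $O(\eta\varrho+\eta\tau\varrho^2+\eta/\tau)$, as needed.
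\end{proof}

\subsection{Local energy decay} Let $a_j=\arctan(c_j(x-x_j)/M)$, where $M$ is a large universal constant, and set $\cM_j=\cT_j^*a_j\cT_j$. This is a bounded symmetric operator.

\begin{lemma}\label{l:vir}
There is a universal $\gamma>0$ such that, at scale $c_j$,
\[
\frac d{dt}\la\cM_jY,Y\ra\le-\gamma\|W_j\|_{H_w^{1/2}}^2+O(\zeta^2/\tau)+2\la\cM_jY,(\p_t-\cP_U)Y\ra.
\]
\end{lemma}

\begin{proof}
We drop the index $j$. The dependence of $\cM$ on $c$ contributes $O(|\dot c|\zeta^2)=O(\zeta^2/\tau)$. We omit this and the source term $(\p_t-\cP_U)Y$ below. Let $h=\Pi Y$ and $w=Th=\Pi W$. On $L^2_+$ we have $N=(X-x_j-i)^{-1}$, so $[N,\p_y]=N^2$, and $[N,P^1_V]=-2NT_VN$ by \eqref{XP}. Then \eqref{inter} gives
\[
w_t=P_Vw+2iN\big((\dot x-1-2V)Nh\big).
\]
We now differentiate $\int aW^2dy$. We have $a_t=-\dot xa'$ with $\dot x\ge\frac12$. By Lemma~\ref{l:KM}, this term and the linear part of the equation together contribute at most $-2\gamma\|W\|^2_{H_w^{1/2}}$.

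We claim that the other contributions are bounded by $\zeta^2\tau^{-1}\|\jy^{-1/4}W\|$. For the last term in the equation this follows from \eqref{C1}, as its product with $\jy^{1/4}$ has norm at most a multiple of
\[
\|\jy^{-\frac74}(\dot x-1-2V)(h-h(i))\|\les\zeta^2/\tau.
\]
For the term $P_V^1w$, let $k=(1-\Pi)(Vw)$. Then $\Re(\bar wP^1_Vw)=-\p_y(V|w|^2)+2\Re(w\bar k_y)$, so
\[
2\int aW\,\cP_V^1W\,dy=4\int a'V|w|^2dy+4\Re\int a\,w\,\tilde w\,dy,\qquad\tilde w=P^1_Vw+2\bar k_y\in L^2_+.
\]
The first integral is $O(\zeta\tau^{-1}\|\jy^{-1/4}W\|^2)$. Writing $a=\int_M^\infty y(y^2+s^2)^{-1}ds$ and taking residues, the second integral equals $\pi i\int_M^\infty w(is)\tilde w(is)\,ds$. By Cauchy's formula and \eqref{C1},
\begin{gather*}
|w(is)|\les s^{-\frac14}\|\jy^{-\frac14}W\|,\qquad|w'(is)|\les s^{-\frac32}\zeta,\qquad|p(is)|\les s^{\frac12}\zeta/\tau,\\
|\tilde w(is)|\les|p(is)w'(is)|+\int\frac{|pw|\,dy}{y^2+s^2}\les s^{-1}\zeta^2/\tau.
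\end{gather*}
This proves the claim. Finally,
\[
\zeta^2\tau^{-1}\|\jy^{-\frac14}W\|\les\zeta^{\frac{11}4}\tau^{-1}\|W\|_{H^0_w}^{\frac14}.
\]
Young's inequality concludes the proof, since $(\zeta^{11/4}/\tau)^{8/7}\les\zeta^2/\tau$.
\end{proof}

The operator $\cM_j$ is nonlocal, so we must also estimate its interaction with the source terms of the other solitons.

\begin{lemma}\label{l:cross}
For all $j$ and $k$ we have, at scale $c_k$,
\[
|\la Y,\cT_k^*G_k+E_k\ra|+|\la\cM_jY,\cT_k^*G_k+E_k\ra|\les\eta\ell_k^2.
\]
\end{lemma}

\begin{proof}
The terms with $E_k$ are handled by \eqref{floor}. The bounds for $\la W_k,G_k\ra$ and $\la a_kW_k,G_k\ra$ follow by duality. It remains to consider $\la\cT_k\cM_jY,G_k\ra$ for $j\ne k$.

In $\cC_k$, the functions $\Theta_j-1$ and $a_j-a_j(x_k)$ are $O(\tau^{-1/2})$ in $W^{1,\infty}$. For any cutoff $\chi$ of $\cC_k$, the operator $\chi\Pi(1-\tc)$ has norm $O(\tau^{-1/2})$ from $L^2$ to $W^{1,\infty}$. Using also the boundedness of $\Pi$ for the norm \eqref{cald}, we see that each of the operators $\mathcal O=\cT_j-1$, $\cT_j^*-1$, $a_j-a_j(x_k)$ satisfies
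\[
\|\chi\mathcal OF\|_{H_w^{1/2}}\les\tau^{-\frac12}\big(\|\tc F\|_{H_w^{1/2}}+\|F\|\big).
\]
The function $Y-\cT_k^*W_k$ lies in the span of $Q$ and $yQ$, so $\|Y\|_{H_w^{1/2}}\les\ell_k+\zeta$. Composing the three bounds, we obtain $\|\chi(\cM_j-a_j(x_k))Y\|_{H_w^{1/2}}\les\ell_k$ for every cutoff $\chi$. By \eqref{loc}, $\|\chi\cT_k\cM_jY\|_{H_w^{1/2}}\les\ell_k$. This suffices in view of the support of $G_k$.
\end{proof}

We now return to the original variables and define
\[
\mathcal E=\|Y\|^2+\sqrt\ep\sum c_j^2\la\cM_jY,Y\ra=\|Z\|^2+O(\sqrt\ep\,t^{2\delta}).
\]
The transport term in \eqref{Yt} contributes $O(\ep t^{2\delta-1})$ to $\dot{\mathcal E}$. Indeed, by \eqref{far} and Calder\'on's estimate, the commutators of $b\p_x$ with $\Pi$, $\Theta_j$, $\bar\Theta_j$ and $a_j$ all have norm $O(\ep/t)$. When we undo the scaling, the time derivatives in Lemmas~\ref{l:vir} and \ref{l:cross} are multiplied by the corresponding speed. The square of the second term in $\ell_j$ equals $c_j^{-3}t^{2\delta-1}$. Therefore
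\[
\dot{\mathcal E}\le-\frac\gamma2\sqrt\ep\sum c_j^3\ell_j^2+O\Big(\ep\sum c_j^3\ell_j^2+\sqrt\ep\,t^{2\delta-1}\Big).
\]
For small $\ep$ the first error term is absorbed. Integrating, and using \eqref{jump} and \eqref{YZ} at the $O(1)$ times $t_j$, we arrive at
\begin{equation}\label{LE}
\|Z(t)\|^2\le R^2+O(\sqrt\ep\,t^{2\delta}),\qquad\sum_j\int_{t_j}^tc_j^3\ell_j^2\,ds\les\ep^{-\frac12}t^{2\delta}.
\end{equation}
This improves the second bound in \eqref{B1}. Also, by \eqref{far}, \eqref{Phi} and \eqref{cdot},
\[
\|F\|+\Big|\int F\,dx\Big|\les\ep t^{-\frac32}+\ep t^{-1}\sum c_j^{\frac52}\ell_j.
\]
By \eqref{LE}, the integral of this over $[s,2s]$ is $O(\ep^{3/4}s^{\delta-1/2})$. Hence the left hand side of \eqref{B2} is $O(\ep^{3/4})$.

\subsection{The $H^2$ bound} We use the Benjamin-Ono energy $\mathcal H=2\|L^2q\|^2$. By the Gagliardo-Nirenberg inequalities, $\|U\|_{H^2}$ is bounded in terms of $\mathcal H$ and $\|U\|$. By conservation of $\|u\|$, we have $\|U\|\le R+1$. If we show that $\mathcal H$ changes by $O(\ep^{3/4})$, then the first bound in \eqref{B1} is improved, for a choice of $K$ depending only on $R$.

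The difference $L^2q-D^2q=-D\Pi(Uq)-\Pi(UDq)+\Pi(U\Pi(Uq))$ is bounded in $H^1$. Differentiating $\mathcal H$ in the direction $F$, we find
\begin{equation}\label{Ht}
\dot{\mathcal H}=2\int U_{xx}F_{xx}\,dx+\int\Xi\,F_x\,dx+O(\|F\|).
\end{equation}
Here $\Xi$ is a finite sum of terms which are either bounded in $H^1$, or obtained from $U_{xx}$ by applying $\Pi$, complex conjugation, and multiplication by $q$ or $\bar q$. Let $\omega_j=\la c_j(x-x_j)\ra^{-1}$. By \eqref{cald},
\[
\|\Xi\|\les1,\qquad\|\omega_j\Xi\|_{H^{1/2}}\les k_j:=1+\|\omega_ju_{xx}\|_{H^{1/2}}.
\]
To control $k_j$ we use Kato's smoothing argument \cite{K}. Differentiating $\int\arctan(c_j(x-x_j))u_{xx}^2\,dx$ along \eqref{gbo}, and using Lemma~\ref{l:KM} and \eqref{B1}, gives
\begin{equation}\label{kato}
\int_s^{2s}c_jk_j^2\,dt\les s,\qquad s\ge t_j.
\end{equation}

For $t\le1$ an integration by parts gives $\dot{\mathcal H}=O(\ep)$. The jumps of $\mathcal H$ are $O(\ep)$ by \eqref{jump}, and the term $O(\|F\|)$ has already been estimated. For $t\ge1$, the contributions of $\Psi$ and $\dot c_j\p_c\Delta_j$ to \eqref{Ht} are $O(\ep t^{-7/6})$. This follows from \eqref{far}, \eqref{cdot} and the identity
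\[
\int U_{xx}(bU_x)_{xx}\,dx=\int\tfrac32b_xU_{xx}^2+b_{xx}U_xU_{xx}\,dx.
\]

For $\Phi_j$ we work at scale $c=c_j$. By \eqref{Phi}, $|\int\Xi\,\Phi_j''dy|\les k_j\eta\ell_j/\tau$. In the original variables this integral is multiplied by $c^3$. For the leading term, we view \eqref{Phij} as a function $\Phi_j=\Gamma(y,V)$. In the cone $|u|\les\zeta\jy^{-1}$, so
\begin{gather*}
|\Gamma_{yV}|+|\Gamma_{yyV}|\les\eta\jy^{-2},\qquad|\Gamma_{VV}|+|\Gamma_{yVV}|\les\eta\zeta^2\jy^{-2},\\
|\Gamma_{VVV}|\les\eta\zeta\jy^{-1},\qquad\|\Gamma_{yyy}\|\les\eta\ell_j/\tau.
\end{gather*}
One integration by parts shows that $\int V_{yy}\Phi_j'''dy$ equals
\[
\int\tfrac52(\Gamma_{yV}+\Gamma_{VV}V_y)V_{yy}^2+(\Gamma_{VVV}V_y^3+3\Gamma_{yVV}V_y^2+3\Gamma_{yyV}V_y+\Gamma_{yyy})V_{yy}\,dy.
\]
In the cone $\zeta^2|V_y|\les\zeta^2c^{-2}t^{-1/6}\les c^{-2}$. For the $V_y^3$ term we also use $\|V_y\|_{L^2(J)}\les\zeta\jy^{-1}$. Further, $\|V_{yy}\|+\|\tc_jV\|_{H_w^{5/2}}\les c^{-3}k_j$. Interpolating with \eqref{ell}, we obtain
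\[
\Big|\int U_{yy}\Phi_j'''dy\Big|\les\eta c^{-2}\|\tc_jV\|_{H^2_w}^2+\eta\frac{\ell_j}\tau(1+\|V_{yy}\|)\les\eta c^{-5}\frac{k_j\ell_j}\tau.
\]
In the original variables this integral is multiplied by $c^7$. Altogether, the contribution of $\Phi_j$ to \eqref{Ht} is $O(\ep t^{-1}c_j^2k_j\ell_j)$. By \eqref{LE} and \eqref{kato}, its integral over $[s,2s]$ is $O(\ep^{3/4}s^{\delta-1/2})$. This is summable over dyadic $s$, and the bootstrap argument is complete.

\section{Scattering and the proof of the main theorems}\label{s:scat}

\subsection{The global bounds} The solution is global, and for $t\ge1$ we have shown that
\begin{equation}\label{g1}
\|v\|_{H^2}+\Big|\int v\,dx\Big|+t^{\frac12}\|\Pi v\|_{L^\infty}\les1,\qquad|\dot c_j|\les t^{-\frac32},\qquad c_j\approx t_j^{-\frac12},
\end{equation}
with constants depending only on $R$. The numbers $c_j(t)$ are within $O(t^{-1/2})$ of distinct speeds of $U(t)$, and all other speeds of $U(t)$ are $O(t^{-1/2})$.

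We can also compare the speeds of $U(t)$ with those of $u_0$. The improved form of \eqref{B2} gives $|B_t-B_0|\les1$ on the line $\Im\kappa=\ep^{1/4}$. Suppose that one of the two Lax operators has a negative eigenvalue $\lambda$ at distance at least $s$ from $0$ and from all negative eigenvalues of the other. Evaluating both Weyl functions at $\lambda+i\ep^{1/4}$ and using \eqref{wu} and \eqref{Bb}, we get $s\ep^{-1/4}\les s^{-1}$. Therefore
\begin{equation}\label{g2}
\begin{gathered}
\operatorname{dist}_H\big(\{0\}\cup\{c_j(t)\},\{0\}\cup\{\text{speeds of }u_0\}\big)\les\ep^{\frac18}+t^{-\frac12},\\
|c_j(t)-c_k(t)|+t^{-\frac12}\gtrsim1\qquad(j\neq k).
\end{gathered}
\end{equation}

Next, write $v_t=\p_x(|D|v-v^2)+F_v$. Then
\[
F_v=F+\sum\big((\dot x_j-c_j)\p_xQ_j-\dot c_j\p_cQ_j\big)-\p_x\Big(2v\sum Q_j+\sum_{j\ne k}Q_jQ_k\Big).
\]
On any time interval where the list is fixed we have
\begin{equation}\label{g3}
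\|Z(v)\|\les t^\delta,\qquad\int_s^{2s}\|F_v\|+\sum\big(|\dot x_j-c_j|+t|\dot c_j|\big)\,dt\les s^{\delta-\frac12}.
\end{equation}
Here the constants may also depend on $\ep$ and on the entry times of the solitons in the list. Indeed, $Z(U)-Z(v)$ consists of the terms $Z(Q_j)=(x-c_jt)Q_j$ and of cross terms bounded by $t|\Pi Q_j|(|\Pi v|+\sum_{k\ne j}|\Pi Q_k|)$. All are $O_{L^2}(t^\delta)$ by \eqref{C1}. The second bound follows from \eqref{C3}, \eqref{ell} and \eqref{LE}.

Now let $u_0$ be any datum satisfying \eqref{hyp}, and approximate it in that norm by Schwartz data. The solutions are uniformly bounded in $H^2$, and converge in $H^1$ locally uniformly in time. Along a subsequence the number of solitons is constant, and each $t_j$ converges in $[1,\infty]$. We discard the solitons with $t_j\to\infty$. The parameters of the others are locally bounded and uniformly Lipschitz, so they converge along a further subsequence. The bounds \eqref{g1}, \eqref{g2} and \eqref{g3} then pass to the limit.

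By \eqref{g1}, $c_j(t)$ has a positive limit $c_j^+$, with $|c_j(t)-c_j^+|\les t^{-1/2}$. For $t<t_j$ we set $x_j(t)=x_j(t_j)$, and note that $|\Pi Q^g_{c_j^+}|\les c_j^+\les t^{-1/2}$. This proves part a) of Theorem~\ref{t:main}. Part c) and the separation of the speeds follow from \eqref{g2}, and \eqref{g3} gives the convergence of $x_j(t)-c_j^+t$. It remains to show that $v$ scatters in $L^2$. The $H^s$ statement then follows by interpolation.

\subsection{The linear asymptotics} In this subsection we set $p=\Pi v$, $z=\Pi Z(v)$, and $\mathcal J=x+2tD=e^{itD^2}xe^{-itD^2}$. Then
\begin{equation}\label{Jp}
\mathcal Jp=z+2t\Pi(vp)+\frac i{2\pi}\int v\,dx,\qquad\|p\,\mathcal Jp\|\les1.
\end{equation}
Let $\psi$ be a Schwartz function with Fourier support in a fixed compact subset of $(0,\infty)$, and let $\psi_1=D^{-1}\psi$. Integration by parts gives
\begin{align}
t\int p^2\bar\psi&=\int p^2\overline{\mathcal J\psi_1}-\int p(\mathcal Jp)\bar\psi_1,\qquad
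2t\int|p|^2\bar\psi=\int(\bar p\,\mathcal Jp-p\,\overline{\mathcal Jp})\bar\psi_1,\label{n1}\\
4t\int p^3\bar\psi&=3\int p^3\overline{\mathcal J\psi_1}-3\int p^2(\mathcal Jp)\bar\psi_1.\label{n2}
\end{align}
From \eqref{Jp} and \eqref{n1} we obtain
\begin{equation}\label{s1}
|\la p,\mathcal J\psi\ra|\les t^\delta\|\psi\|+t^{-\frac12}\|\mathcal J\psi\|.
\end{equation}

For the full nonlinearity there is a further cancellation. We have $\int\bar p^2\bar\psi=0$, and by \eqref{Jp}
\[
\mathcal Jp+\overline{\mathcal Jp}=Z(v)+2t(p^2+\bar p^2+|p|^2),\qquad\la\mathcal Jp,p\psi_1\ra=\la z+2tvp,p\psi_1\ra.
\]
Inserting these in \eqref{n1}, all cubic terms but one cancel:
\[
t\int v^2\bar\psi=\int p^2\overline{\mathcal J\psi_1}+\int(\bar pz-pZ(v))\bar\psi_1-2t\int p^3\bar\psi_1.
\]
Applying \eqref{n2} to the last term, we conclude that
\begin{equation}\label{s2}
|\la v^2,\psi\ra|\les t^{\delta-\frac32}(\|\psi\|+\|\mathcal J\psi\|).
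\end{equation}

Let $\theta\in C_c^\infty(0,\infty)$, and consider the profile $h(t)=\theta(D)e^{-itD^2}p(t)$. By \eqref{s1}, for any $k$ with $\la x\ra k\in L^2$,
\[
|\la h,xk\ra|\les t^\delta\|k\|+t^{-\frac12}\|xk\|.
\]
Taking $k=x^{-1}h\,1_{|x|>s^{1/4}}$ gives $\|h(t)\|_{L^2(|x|>s^{1/4})}\les s^{\delta-1/4}$ for $s\le t\le2s$. By \eqref{s2}, $\|\la x\ra^{-1}h_t\|\les t^{\delta-3/2}+\|F_v\|$. Combining these two bounds with \eqref{g3}, we get
\[
\|h(t)-h(s)\|\les s^{\delta-\frac14},\qquad s\le t\le2s.
\]
So $h(t)$ converges in $L^2$.

The high frequencies of $v$ are uniformly small by the $H^2$ bound. For the low frequencies, let $v_\mu$ be a smooth truncation of $v$ to $|\xi|\les\mu$. By \eqref{g1} and \eqref{g3}, $\|(x+2t|D|)v\|\les t^{1/2}$. Hence $\|xv_\mu\|\les\mu t+t^{1/2}+\mu^{-1}$. Also $\|v_\mu\|_{L^\infty}\les t^{-1/2}$. Splitting the line at $|x|=\mu^{1/2}t$, we find
\[
\limsup_{t\to\infty}\|v_\mu(t)\|\les\mu^{\frac14}.
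\]
Thus $e^{-t\p_x|D|}v(t)$ converges in $L^2$, and Theorem~\ref{t:main} is proved.

\subsection{Small data} To prove Theorem~\ref{t:small}, modify $g$ outside $[-1,1]$ so that $g=s^4g_0$ with $g_0\in C_c^\infty$. The function $u^\lambda=\lambda u(\lambda^2t,\lambda x)$ solves \eqref{gbo} with $g_0$ replaced by $\lambda^{-2}g_0(\cdot/\lambda)$. Let $\ep_0$ and $C$ be the constants of Theorem~\ref{t:main} for $R=1$. Fix $\lambda\ge C$ so large that the new $g_0$ has $C^{10}$ norm at most $\ep_0$.

For small enough data, Theorem~\ref{t:main} applies to $u^\lambda$. It gives $|u|\le C/\lambda\le1$, so the modification of $g$ plays no role. By \eqref{decay} and conservation of the $L^2$ norm, each speed satisfies $c_j^+\les\|u^\lambda(0)\|^2$. Distinct speeds are at least $1/C$ apart, so for small data there is at most one. \qed

\end{document}
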